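\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{main}{Main Theorem}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{defio}{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\newtheorem{examp}[thm]{Example}

\newcommand{\CC}{{\mathbf C}}
\newcommand{\NN}{{\mathbf N}}
\newcommand{\FF}{{\mathbf F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\epsilon}

\title{\bf Series of Hypersurface Singularities\\ of Bounded Modality}
\author{Claude}
\date{Autonomous unpublished manuscript}

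\begin{document}
\maketitle

\section*{Introduction}

Much of what is known about critical points of holomorphic functions was first
read off from lists. The earliest lists were ordered by codimension. Arnold
found that they become far more regular if they are ordered by the modality,
the number of moduli which occur among the small deformations of a function.

In modality zero there are the series $A_k$ and $D_k$ and three exceptions.
In modality one there are the singularities $T_{p,q,r}$ and fourteen
exceptions. In modality two there are eight infinite series and finitely many
further classes, see \cite{A1,AGV}. So in each case an infinite list can be
written down in finitely many lines. This is the outcome of a long case by case
analysis, which gives no reason why the same should happen for any larger
modality.

In fact the lists do not even tell us what to prove. Arnold wrote in \cite{A1}
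that ``although the series undoubtedly exist, it is not at all clear what a
series is'', and he asked for an objective definition,
\cite[Problem 1975-17]{A2}.

\medskip

Subsequent work started from his remark that series are related to non-isolated
singularities. Iomdin \cite{Io} and Siersma \cite{S2} studied the functions
$f+x^N$, where $f$ has a curve of critical points, and Siersma \cite{S1}
classified the first singularities along a line. Mond introduced the notion of
a stem, and Pellikaan \cite{Pe} characterized stems by the transversal type
$A_1$. Schrauwen \cite{Sc} gave a topological definition of series for plane
curves. These results describe the series which belongs to a given non-isolated
singularity. They do not say how much of the classification is accounted for by
series, and to our knowledge finiteness of the complete list has remained open
beyond the small modalities in which it has been computed. (In positive
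characteristic bounded right modality leads to finitely many algebraic
families, see Svoray \cite{Sv}, so that infinite series do not arise.)

\medskip

We propose a definition which uses nothing but adjacency and the Milnor number
$\mu$, and we prove that it has the property suggested by the lists, in every
modality and in any number of variables.

By a {\it stratum} we mean an irreducible component of the set of germs with a
given finite Milnor number. Its modality is that of its general member. A
stratum $X'$ is {\it adjacent} to $X$ if it is contained in the closure
$\overline X$. We order $\NN^r$ componentwise, with $0\in\NN$, and put
$|a|=\sum a_i$.

\begin{defio}
A {\it series of rank $r\geq0$} is a family of strata $X_a$, $a\in\NN^r$, for
which there is a group $G$ of permutations of the $r$ indices such that
\begin{enumerate}
\item $\mu(X_a)=\mu(X_0)+|a|$,
\item $X_b\subset\overline{X_a}$ if and only if $\sigma b\geq a$ for some
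$\sigma\in G$.
\end{enumerate}
\end{defio}

The members of a series thus correspond bijectively to $\NN^r/G$. A series of
rank zero is a single stratum. The singularities $T_{p,q,r}$ with $p,q,r\geq3$
form a series of rank three with the full symmetric group.

\begin{main}
\label{mainA}
The modality is constant on every series. For every $m$ the set of strata of
modality $m$ is the disjoint union of finitely many series.
\end{main}

So a set of strata can be covered by finitely many series if and only if the
modality is bounded on it. It also follows that the number of strata of
modality $m$ and Milnor number $\mu$ is a quasi-polynomial in $\mu$ for large
$\mu$.

The second result generalizes the fact that the simple singularities are
confined by the three classes $P_8,X_9,J_{10}$.

\begin{main}
\label{mainB}
For every $m$ there are finitely many strata, such that an isolated singularity
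has modality greater than $m$ if and only if it lies in the closure of one of
them. In particular there is a number $k(m)$, independent of the Milnor number,
such that the $k(m)$-jet decides whether an isolated singularity has modality
at most $m$.
\end{main}

This answers Arnold's question for the series which occur in the classification
by modality. He also used the word for families like $J_{k,0}$, $k\geq2$, along
which the modality grows. Those are not series in our sense, and we prove no
structure theorem for them.

\medskip

The paper is organized as follows. The first section collects what we need on
strata and modality, using the map which assigns to a function its critical
values. In the second we show that a limit of singularities of bounded modality
has a reduced polar curve, and a compactness argument makes this uniform.

In the third section we prove that the coefficients of high order of a function
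along the branches of its polar curve can be moved independently. The orders of
vanishing along these branches become the indices of the series in the fourth
section. The fifth section concludes the proofs and relates our series to
stems, and the last one states some questions.

\section{strata and modality}

We fix a number $n\geq2$ of variables and return to the dependence on $n$ in
remark \ref{stable}. Since isolated singularities are finitely determined, we
are free to work with formal power series. This has the advantage that limits
exist.

\subsection{cylinders}

\begin{nota}
Let $\OO=\CC[[x_1,\dots,x_n]]$ with maximal ideal $\mm$, let $E=\mm^2$, and let
$j^k:E\to\mm^2/\mm^{k+1}$ be the jet map. We identify jets with polynomials.
The Jacobian ideal of $f$ is denoted by $J(f)$, and $f$ is called
{\it isolated} if $\mu(f)=\dim\OO/J(f)$ is finite.
\end{nota}

A {\it cylinder} is the preimage of a constructible set under some $j^k$.
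Closure, codimension and irreducible components of a cylinder are taken in the
Zariski topology of the jet space, and do not depend on $k$. Every non-empty
cylinder contains isolated germs.

By Nakayama's lemma an ideal $\mathfrak a$ has colength at least $c$ if and
only if $\mathfrak a+\mm^c$ has. This condition is expressed by the vanishing
of minors in those coefficients of the generators which have degree less than
$c$, and the same is true over any field. We refer to this as the {\it rank
criterion}. It shows that $\{\mu\geq c\}$ is a closed cylinder. Hence there are
finitely many strata for each value of $\mu$.

\begin{defi}
For an irreducible closed cylinder $Y$ let $\mu(Y)$ be the generic, that is the
least, value of $\mu$ on $Y$. The {\it excess} of $Y$ is
$$\ex(Y)=\mu(Y)-1-\codim Y.$$
\end{defi}

Note that $Y$ is the closure of a stratum if and only if it is maximal among
the irreducible closed cylinders with generic Milnor number $\mu(Y)$.

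The next lemma is a form of the compactness familiar from arc spaces, cf.\
\cite{DL}. The use of limit power series to get uniform statements is known
from the theory of log canonical thresholds, cf.\ \cite{FM}.

\begin{lemma}
\label{compact}
Suppose $F_1\supset F_2\supset\dots$ are closed cylinders, each of which meets
an open cylinder $U$. Then their intersection meets $U$.
\end{lemma}

\begin{proof}
Since $U$ is a finite union of principal open sets, we may assume
$U=\{p\neq0\}$. Choose a countable subfield $\CC_0\subset\CC$ which contains
the coefficients of $p$ and of equations for all $F_i$. Consider the polynomial
ring over $\CC_0$ in the coordinates of $E$, with $p$ inverted. The equations
generate a proper ideal in it, because any finitely many have a common zero in
$U$. The residue field of a maximal ideal containing them is countable, so it
embeds into $\CC$ over $\CC_0$. This yields the required point.
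\end{proof}

\subsection{critical values}

Let $f$ be isolated and convergent, and let $F_u$, $u\in(\CC^\mu,0)$, be a
miniversal unfolding for right equivalence, constants included. The
Lyashko--Looijenga map $\Lambda$ assigns to $u$ the monic polynomial of degree
$\mu$ whose roots are the critical values of $F_u$, counted with multiplicity.
It is holomorphic. We use the following classical facts on the right modality
$\md f$.

\begin{enumerate}
\item[(a)]
The modality is upper semicontinuous, see \cite{AGV,GN}. It is zero precisely
for the singularities $A_k,D_k,E_6,E_7,E_8$.
\item[(b)]
If all critical values of $F_u$ coincide, then $F_u$ has only one critical
point, \cite{Ga,La}. So the fibre of $\Lambda$ through $0$ is the
$\mu$-constant locus with critical value zero. By Gabrielov \cite{Ga} its
dimension is $\md f$. In terms of $E$ this is the formula $\mu=c+m+1$ of
\cite[\S15]{AGV}, where $c$ is the codimension, that is
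$$\md f=\max\{\ex(\overline X)\mid X\text{ is a stratum containing }f\}.$$
\item[(c)]
Versality is open: at any point $u$ near $0$ the base is the product of the
bases of miniversal unfoldings of the critical points of $F_u$, cf.\ \cite{Te}.
\end{enumerate}

In particular the modality of a stratum $X$ is $\ex(\overline X)$.

\begin{lemma}
\label{excess}
If an isolated germ $f$ lies in an irreducible closed cylinder $Y$, then
$\md f\geq\ex(Y)$. The isolated germs of modality at most $m$ form a union of
open cylinders.
\end{lemma}

\begin{proof}
The general members of $Y$ lie in a stratum of Milnor number $\mu(Y)$ and of
codimension at most $\codim Y$. By (b) their modality is at least $\ex(Y)$.
Their jets accumulate at those of $f$, so the first claim follows from (a).

Consequently a germ with $\mu\leq c$ has modality greater than $m$ if and only
if it lies in the closure of one of the finitely many strata with $\mu\leq c$
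and modality greater than $m$. This gives the second claim.
\end{proof}

\begin{lemma}
\label{add}
Let $h$ be a polynomial with an isolated critical point at $0$. Suppose $h$ is
a limit of polynomials of bounded degree, each with $s$ distinct non-simple
critical points, and these points tend to $0$. Then $\md h\geq s$.
\end{lemma}

\begin{proof}
By versality there are parameters $u$ arbitrarily close to $0$ in the
miniversal base of $h$, for which $F_u$ has $s$ non-simple critical points. In
the decomposition (c) at $u$ take the product of the loci on which Milnor number
and critical value stay constant. It lies in a single fibre of $\Lambda$, and
by (b) its dimension is at least $s$. The local dimension of fibres is upper
semicontinuous, so the fibre through $0$ has dimension at least $s$, too.
\end{proof}

\subsection{jumps of the Milnor number}

We need Grothendieck's connectedness theorem \cite[XIII.2.1]{Gr} in the
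following form. Suppose a subgerm of an irreducible analytic germ of dimension
$N$ is defined by $n$ equations. If it is the union of two closed subgerms,
neither of which contains the other, then they intersect in dimension at least
$N-n-1$.

\begin{lemma}
\label{pure}
Let $Y$ be an irreducible closed cylinder. Then every irreducible component
$Y'$ of $Y\cap\{\mu>\mu(Y)\}$ has codimension one in $Y$.
\end{lemma}

\begin{proof}
Choose an isolated $f\in Y'$ on no other component, and $k>\mu(f)$ so large that
all these cylinders are defined by $k$-jets. By finite determinacy we may
replace $f$ by its $k$-jet. Let $V$ be an irreducible component of the analytic
germ $(j^kY,f)$ and consider the germ at $(f,0)$ of
$$C=\{(w,p)\in V\times\CC^n\mid dw(p)=0\}.$$
It is finite over $V$, and the Milnor numbers in each fibre add up to
$\mu(f)>\mu(Y)$. So $V\times0$ is a component of $C$, and the union $C'$ of the
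other components is not empty.

A point $(w,0)\in C'$ is a limit of points $(w',p')\in C$ with $p'\neq0$. Hence
$\mu(w)\geq\mu(w')+1>\mu(Y)$, which means $w\in Y'$. On the other hand $C$ is
defined by $n$ equations in $V\times\CC^n$, so $C'$ meets $V\times0$ in
dimension at least $\dim V-1$. The claim follows.
\end{proof}

\begin{cor}
\label{step}
Suppose a stratum $X$ is contained in an irreducible closed cylinder $Y$ and
$\mu(X)=\mu(Y)+1$. Then $\codim X=\codim Y+1$. In particular the modality is
constant on every series.
\end{cor}

\begin{proof}
Let $Y'$ be a component as in lemma \ref{pure} which contains $X$. Then
$\mu(Y)<\mu(Y')\leq\mu(X)$, so $Y'=\overline X$ by maximality. If an index of a
series is raised by one, then Milnor number and codimension both increase by
one, and the excess is unchanged.
\end{proof}

\section{limits of bounded modality}

The germs of modality at most $m$ form an open set, but at first sight
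infinitely many cylinders are needed to cover it, since $\mu$ is unbounded. In
this section we find another invariant which is bounded on this set. To do so
we have to understand the non-isolated germs which occur as limits.

\subsection{stems}

\begin{defi}
Let $\kappa(f)$ be the colength of the ideal generated by $J(f)$ and the minors
of size $n-1$ of the Hessian matrix of $f$. A germ $f\in E$ is called a
{\it stem} if it is not isolated and $\kappa(f)<\infty$.
\end{defi}

So a stem has a curve of critical points with transversal type $A_1$. For
irreducible curves this agrees with Mond's notion by \cite{Pe}, but we allow
several branches.

\begin{lemma}
\label{kappa}
The condition $\kappa\geq4$ is given by polynomial equations in the $5$-jet.
It fails for all simple singularities.
\end{lemma}

\begin{proof}
The first claim is the rank criterion. Modulo $J(f)$ the Hessian transforms as
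a bilinear form, so $\kappa$ is invariant under right equivalence. The normal
forms of $A_k,D_k,E_6,E_7,E_8$ give the values $0,1,2,2,3$.
\end{proof}

\begin{prop}
\label{bad}
Suppose $f\in E$ has $\kappa(f)=\infty$, and $h$ is isolated with
$h-f\in\mm^{6s}$. Then $\md h\geq s$.
\end{prop}

\begin{proof}
We deform $h$ so that it agrees with $f$ to order five at $s$ different points.
By finite determinacy we may assume that $h$ is a polynomial.

There is an arc $0\neq\gamma\in(t\CC[[t]])^n$ on which $J(f)$ and the Hessian
minors vanish. The points $p_j=\gamma(jt)$, $1\leq j\leq s$, are distinct over
the field $\CC((t))$. The expansion of $f$ at $p_j$ has $\kappa=\infty$, because
its ideal vanishes on the non-zero arc $z\mapsto\gamma(jt+z)-\gamma(jt)$.

Write $h-f=\sum_{|\alpha|=6s}g_\alpha x^\alpha$ with $g_\alpha\in\OO$. Divide the
linear factors of each monomial $x^\alpha$ into $s$ groups of six, and replace
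$x_i$ by $x_i-\gamma_i(jt)$ in the $j$-th group. After adding $f$ we get a
series $h_t\in\CC[[x,t]]$ with $h_0=h$, which has the same $5$-jet as $f$ at each
$p_j$.

To obtain a polynomial, take $q\geq6$ with $q>\deg h$ and apply Weierstrass
division by
$$\prod_{j=1}^s(x_i-\gamma_i(jt))^q,\qquad i=1,\dots,n.$$
The remainder $h^*_t\in\CC[[t]][x]$ has the same $5$-jets at the $p_j$ as $h_t$,
and $h_0^*=h$.

Now consider the tuples which consist of a polynomial of degree less than $qs$
in each variable and $s$ distinct points at which it has $\kappa\geq4$. They
form a locally closed set in an affine space. The arc $(h^*_t,p_1,\dots,p_s)$
has its generic point in this set. So $(h,0,\dots,0)$ is in the Zariski closure,
which equals the closure in the classical topology. Lemmas \ref{kappa} and
\ref{add} complete the proof.
\end{proof}

\subsection{reduced polar curves}

\begin{nota}
Given linear coordinates $(x,y)=(x,y_2,\dots,y_n)$, we write $f_y$ for the tuple
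of derivatives with respect to the $y_j$, and $D=\det f_{yy}$. The {\it polar
curve} of $f$ is defined by $f_y=0$. For $K\geq1$ we put
$$\Omega_K=\{f\in E\mid\dim\OO/(f_y,xD)\leq K\}.$$
By the rank criterion this is an open cylinder defined by $(K+1)$-jets. We let
$\Omega_K^*$ be the union of these sets for all linear coordinate systems.
Finitely many systems suffice, since the jet space is Noetherian.
\end{nota}

For convergent germs the next result follows from the standard properties of
generic polar curves. We include an argument which applies to formal series.

\begin{prop}
\label{polar}
If $\kappa(f)<\infty$, then $f\in\Omega_K^*$ for some $K$.
\end{prop}

\begin{proof}
Let $\FF$ be the algebraic closure of the field $\CC(\lambda_2,\dots,\lambda_n)$
of rational functions. Over $\FF$ take as coordinates the linear form
$x=\ell=x_1+\sum\lambda_jx_j$ and $y_j=x_j$. It suffices to show that
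$(f_y,xD)$ has finite colength over $\FF$, for then the rank criterion gives the
same for general complex $\lambda_j$. So let $0\neq\gamma\in(t\FF[[t]])^n$ be an
arc with $f_y(\gamma)=0$. We must show that $u=\ell(\gamma)$ and $D(\gamma)$ are
not zero.

The condition on $\gamma$ says $df(\gamma)=\rho\,\ell$ with $\rho\in t\FF[[t]]$.
The derivations $\theta_j=\partial/\partial\lambda_j$ extend to $\FF$ and act on
the coefficients of series in $t$. They annihilate the coefficients of $f$. If
$H$ is the Hessian of $f$ along $\gamma$ and a prime denotes $d/dt$, we get for
$j\geq2$
$$H\gamma'=\rho'\ell,\qquad
H\theta_j\gamma=(\theta_j\rho)\,\ell+\rho\,dx_j,\qquad
\theta_ju=\gamma_j+\ell(\theta_j\gamma).$$

If $\rho\neq0$, then $\rho'\neq0$, and the first two equations show that $H$ is
invertible over $\FF((t))$. If $\rho=0$, then $H$ has rank $n-1$ because
$\kappa(f)$ is finite. Its kernel is then spanned by $\gamma'$ and contains all
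$\theta_j\gamma$.

Suppose $u=0$. In the first case $f(\gamma)'=\rho u'=0$, so $f(\gamma)=0$ and
$\rho\,\ell(\theta_j\gamma)=\theta_jf(\gamma)=0$. In the second case
$\ell(\theta_j\gamma)$ is a multiple of $\ell(\gamma')=u'=0$. Either way the third
equation gives $\gamma_j=0$ for $j\geq2$. Together with $u=0$ this contradicts
$\gamma\neq0$.

Hence $u'\neq0$, and $\gamma'$ spans a complement of $\ker\ell$. It is orthogonal
to $\ker\ell$ with respect to $H$ by the first equation. In both cases it
follows that $H$ is non-degenerate on $\ker\ell$, that is $D(\gamma)\neq0$.
\end{proof}

\begin{prop}
\label{uniform}
For every $m$ there is an open cylinder $U_m$ which contains all isolated germs
of modality at most $m$ and on which $\kappa$ is finite. Moreover
$U_m\subset\Omega_K^*$ for some $K$.
\end{prop}

\begin{proof}
Let $U_m$ consist of all germs which share their $(6m+5)$-jet with an isolated
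germ of modality at most $m$. It is open by lemma \ref{excess}, since
projections of jet spaces are open maps. By proposition \ref{bad} with $s=m+1$
the invariant $\kappa$ is finite on $U_m$. So by proposition \ref{polar} the
increasing open cylinders $\Omega_K^*$ cover $U_m$. Lemma \ref{compact}, applied
to their complements, shows that one of them contains $U_m$.
\end{proof}

\section{polar curves in families}
\label{fam}

In this section we fix $K$ and coordinates $(x,y)$ and study the germs in
$\Omega=\Omega_K$. Their Milnor numbers are given by orders of vanishing along
the polar curve. Our aim is to find perturbations which change one coefficient
along one branch and nothing of lower order.

\begin{nota}
We use the constants
$$e=K!,\qquad\delta=eK,\qquad L=(K+2)\delta,\qquad k=L+\delta.$$
From now on an {\it arc} is of the form $(t^e,y(t))$ with
$y\in(t\CC[[t]])^{n-1}$. It is a {\it polar arc} of $f$ if $f_y$ vanishes on it.
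\end{nota}

\subsection{polar arcs}

For $f\in\Omega$ the polar curve is a complete intersection, and it is finite of
degree $N\leq K$ over the $x$-axis. It is reduced, since $D$ vanishes on none of
its branches. Let $d_i$ be the order of $x$ and $\nu_i\in\NN\cup\{\infty\}$ the
order of $f$ on the normalization of the $i$-th branch.

Each $d_i$ divides $e$, so there are exactly $N$ polar arcs. The $e$-th roots of
unity permute them by $t\mapsto\zeta t$, and the orbits correspond to the
branches. The orbit of the $i$-th branch consists of $d_i$ arcs. They are series
in $t^{e/d_i}$, which is a uniformizing parameter of the branch.

We recall a formula of Teissier \cite{Te}.

\begin{lemma}
\label{milnor}
For $f\in\Omega$ we have $\mu(f)=\sum_i(\nu_i-d_i)$. The branches of the
critical locus are the polar branches with $\nu_i=\infty$.
\end{lemma}

\begin{proof}
The Milnor number is the sum of the orders of $f_x$ on the branches of the
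polar curve. On each of them $df=f_x\,dx$.
\end{proof}

\begin{lemma}
\label{hensel}
Let $f\in\Omega$ and let $\eta$ be an arc with $f_y(\eta)\equiv0\bmod t^M$,
$M>2\delta$. Then $\ord D(\eta)\leq\delta$, and exactly one polar arc is congruent
to $\eta$ modulo $t^{\delta+1}$. It is the limit of Newton's iteration starting
at $\eta$, and all iterates are congruent to $\eta$ modulo $t^{M-\delta}$.
\end{lemma}

\begin{proof}
We have $x^K\in(f_y,xD)$, and evaluation on $\eta$ gives the bound for
$\ord D(\eta)$. The rest is Hensel's lemma for the system $f_y=0$ with Jacobian
determinant $D$, cf.\ \cite[III.3]{To}.
\end{proof}

In particular distinct polar arcs differ modulo $t^{\delta+1}$. Moreover the
{\it truncated polar arcs}, by which we mean the polar arcs modulo $t^L$, are
exactly the truncations of the solutions of $f_y\equiv0\bmod t^k$. So they
depend only on $j^kf$. We regard them as polynomials of degree less than $L$.

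\begin{defi}
A {\it piece} is a smooth irreducible affine locally closed set
$T\subset j^k\Omega$ with the following data:
\begin{enumerate}
\item a connected finite \'etale Galois cover $\tilde T\to T$, on which the
truncated polar arcs are enumerated without repetition by regular maps
$\eta_1,\dots,\eta_N$, and on which each $\ord D(\eta_\alpha)$ is constant,
\item a linear form $v(y)$, such that for $\alpha\neq\alpha'$ the order of
$v(\eta_\alpha)-v(\eta_{\alpha'})$ is constant on $\tilde T$ and at most $\delta$.
\end{enumerate}
\end{defi}

\begin{lemma}
\label{pieces}
Every constructible subset of $j^k\Omega$ is a finite disjoint union of pieces.
\end{lemma}

\begin{proof}
By Noetherian induction it suffices to find a dense open piece in a given
irreducible locally closed set. The pairs of a $k$-jet and one of its truncated
polar arcs form a constructible set with finite fibres over $j^k\Omega$. Over a
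dense open subset of the given set it is a disjoint union of finite \'etale
covers, and we take a connected Galois cover on which they all split.

At one point choose $v$ such that it separates the arcs modulo $t^{\delta+1}$.
Then this holds at the general point. Finally remove the image of the closed
set on which one of the orders exceeds its generic value, and shrink to a smooth
affine open set.
\end{proof}

\subsection{moving a single coefficient}

We fix a piece and put $P=\tilde T\times\mm^{k+1}$. Adding the $k$-jet to the
second component defines a map $\pi:P\to E$. At each finite jet level it is a
finite \'etale Galois cover of the cylinder over $T$. Cylinders in $P$ are
defined as in $E$, and a regular function on $P$ is a regular function at some
finite level.

Since $\tilde T$ is connected, the roots of unity and the deck transformations
act on the $\eta_\alpha$ by constant permutations, and the two actions commute.
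So the polar branches are numbered consistently on $P$, the $d_i$ are constant,
and the deck transformations permute the pairs $(d_i,\nu_i)$.

For each branch we choose one of its labels $\alpha$ and denote the
corresponding polar arc by $\gamma_i$. We expand
$$f(\gamma_i)=\sum_j c_{i,j}\,t^{je/d_i}$$
and call $j/d_i$ the {\it weight} of $c_{i,j}$. Thus $\nu_i$ is the least $j$ with
$c_{i,j}\neq0$.

\begin{lemma}
The $c_{i,j}$ are regular functions on $P$.
\end{lemma}

\begin{proof}
Since $L>2\delta$, we may start Newton's iteration at $\eta_\alpha$. The only
division in each step is by the value of $D$ on the current iterate. Its leading
term is that of $D(\eta_\alpha)$, a fixed power of $t$ times an invertible
function on $\tilde T$. Hence all iterates, and their $t$-adic limit, have
coefficients which are regular on $P$.
\end{proof}

\begin{prop}
\label{flow}
There is an integer $R_0$ with the following property. If $c_{i,j}$ has weight at
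least $R_0$, then there is a polynomial $g_{i,j}\in\mm^{k+1}$ with coefficients
regular on $\tilde T$, such that the flow
$$f\mapsto f+z\,g_{i,j},\qquad z\in\CC,$$
on $P$ adds $z$ to $c_{i,j}$ and fixes all other coefficients of weight at most
$j/d_i$. The order of $g_{i,j}$ tends to infinity with $j$.
\end{prop}

\begin{proof}
We use Lagrange interpolation. Put $u_\alpha=v(\eta_\alpha)$ and suppose that
$\gamma_i$ has the label $1$. The product
$$\prod_{\alpha\neq1}\big(u_1(t)-u_\alpha(t)\big)=q_0t^q+\dots$$
has constant order $q\leq K\delta<L$, and $q_0$ is invertible on $\tilde T$. It is
invariant under the $e/d_i$ roots of unity which fix $\eta_1$, so $e/d_i$
divides $q$.

Put $\omega=je/d_i$ and $\beta=\omega-q$. We choose $R_0$ so large that
$\omega\geq eR_0$ implies
$$\beta\geq e(k+1)\qquad\text{and}\qquad 2(\beta-\delta)>\omega .$$
Now define
$$g=g_{i,j}=\frac{d_i}{e\,q_0}\sum_{\zeta^e=1}(\zeta t)^\beta
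\prod_{\alpha\neq1}\big(v(y)-u_\alpha(\zeta t)\big).$$
This is invariant under $t\mapsto\zeta t$, hence a polynomial in $x=t^e$ and $y$.
It is divisible by $x^{\lceil\beta/e\rceil}$.

On a polar arc the summand for $\zeta$ vanishes modulo $t^{\beta+L}$, unless the
arc has truncation $\eta_1(\zeta t)$. Since $\beta+L>\omega$ and $e/d_i$ divides
$\beta$, we get
$$g(\gamma_i)\equiv t^\omega,\qquad
g(\gamma_{i'})\equiv0\quad\text{for }i'\neq i\qquad\bmod t^{\omega+1}.$$

It remains to control the motion of the arcs. Let $\gamma$ be a polar arc of $f$.
Then $(f+zg)_y(\gamma)\equiv0\bmod t^\beta$. By lemma \ref{hensel} there is a
polar arc $\tilde\gamma$ of $f+zg$ congruent to $\gamma$ modulo $t^{\beta-\delta}$.
It has the same label, as $\beta-\delta\geq L$. Taylor expansion in $y$ gives
$$(f+zg)(\tilde\gamma)\equiv f(\gamma)+z\,g(\gamma)\bmod t^{2(\beta-\delta)},$$
and the claim follows.
\end{proof}

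\section{from orders of vanishing to series}

We keep the piece of the preceding section and divide $P$ according to those
orders $\nu_i$ which lie below a threshold. The other orders then serve as free
indices. The sets obtained in this way have generically constant Milnor number,
but they need not be whole strata. This will be remedied by raising the
threshold.

\begin{defi}
Let $R\geq R_0$ be an integer. A {\it type} consists of a set $I$ of branches and
values $n_i<Rd_i$ for $i\notin I$. It defines the locally closed cylinder
$$\{\nu_i=n_i\text{ for }i\notin I,\quad\nu_i\geq Rd_i\text{ for }i\in I\}
\subset P.$$
The irreducible components of these cylinders are called {\it $R$-blocks}. There
are finitely many. For a block $W$ and $a\in\NN^I$ we put
$$W_a=W\cap\{\nu_i\geq Rd_i+a_i\text{ for }i\in I\},\qquad
Y(W,a)=\overline{\pi(W_a)}\subset E.$$
The unit vectors of $\NN^I$ are denoted by $\eps_i$.
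\end{defi}

\begin{lemma}
\label{block}
The set $W_a$ is non-empty, irreducible and of codimension $|a|$ in $W$. If $W,W'$
are blocks of the same type and $W_a=W'_a$, then $W=W'$.
\end{lemma}

\begin{proof}
We argue by induction on $|a|$. Among the $i$ with $a_i>0$ choose one for which
$(a_i-1)/d_i$ is maximal, and put $j=Rd_i+a_i-1$. Then $W_a$ is defined in
$W_{a-\eps_i}$ by $c_{i,j}=0$.

The conditions which define the type and $W_{a-\eps_i}$ involve only other
coefficients, and these have weight at most $j/d_i$. So the flow of proposition
\ref{flow} preserves the cylinder of the type. Since $\CC$ is connected, it
preserves its component $W$, and hence $W_{a-\eps_i}$. It therefore gives an
isomorphism
$$W_a\times\CC\longrightarrow W_{a-\eps_i}.$$
The first claim follows. So does the second, because $W_{a-\eps_i}$ is the union
of the flow lines through $W_a$, and the flow does not depend on $W$.
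\end{proof}

Hence the general point of $W_a$ has $\nu_i=Rd_i+a_i$ for all $i\in I$. With lemma
\ref{milnor} we obtain
\begin{equation}
\label{linear}
\begin{aligned}
\mu(Y(W,a))&=\mu(Y(W,0))+|a|,\\
\codim Y(W,a)&=\codim Y(W,0)+|a|.
\end{aligned}
\end{equation}

A deck transformation $\sigma$ permutes the branches and the blocks, and
$\sigma(W_a)=(\sigma W)_{\sigma a}$.

\begin{lemma}
\label{order}
Let $W,W'$ be $R$-blocks.
\begin{enumerate}
\item $Y(W,b)\subset Y(W,a)$ if and only if $\sigma W=W$ and $\sigma b\geq a$ for
some deck transformation $\sigma$.
\item $Y(W',b)=Y(W,a)$ if and only if $\sigma W'=W$ and $\sigma b=a$ for some deck
transformation $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions are clearly sufficient. Conversely suppose
$Y(W',b)\subset Y(W,a)$. As $\pi$ is finite and Galois over its image, the
preimage of $Y(W,a)$ is the union of the translates of the closure of $W_a$ in
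$P$. Since $W'_b$ is irreducible, there is $\sigma$ with
$$(\sigma W')_{\sigma b}\subset\overline{W_a}.$$
So the generic orders on the left are at least those on the right.

In the first case $W'=W$. Then $\sigma I\supset I$, hence $\sigma I=I$ and
$\sigma b\geq a$. The values $n_i$ for $\sigma W$ are at least those for $W$ and
have the same sum, so both blocks have the same type. Since $W$ is closed in the
cylinder of this type, $(\sigma W)_{\sigma b}\subset W_{\sigma b}$. These are
irreducible closed subsets of that cylinder with the same codimension. So they
are equal, and $\sigma W=W$ by lemma \ref{block}.

In the second case $(\sigma W')_{\sigma b}$ and $W_a$ have the same codimension,
hence the same closure and the same generic orders. So the types agree,
$\sigma b=a$, and the two sets are equal. Again lemma \ref{block} applies.
\end{proof}

\begin{lemma}
\label{threshold}
There is $R\geq R_0$ such that for each $R$-block $W$ either all or none of the
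$Y(W,a)$ are closures of strata.
\end{lemma}

\begin{proof}
Start with an $R_0$-block $W$ and call $a\in\NN^I$ {\it redundant} if $Y(W,a)$ is
not the closure of a stratum. In that case $Y(W,a)$ is properly contained in an
irreducible closed cylinder $Y$ with the same generic Milnor number. By
\eqref{linear} the subset $Y(W,a+\eps_i)$ has generic Milnor number $\mu(Y)+1$
and codimension at least two in $Y$. So $a+\eps_i$ is redundant by corollary
\ref{step}.

By Dickson's lemma the redundant vectors are thus those which dominate one of
finitely many minimal ones. Choose $R>R_0$ such that $R-R_0$ is at least as large
as all entries of these minimal vectors, for all $R_0$-blocks. Then redundancy of
$a$ depends only on the numbers $\min(a_i,(R-R_0)d_i)$.

Consider a type for $R$ with index set $I'$. Its cylinder is contained in that of
a type for $R_0$ with index set $I\supset I'$. It is the union, over the
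$R_0$-blocks $W$ of the latter type, of the sets
$$W_a\setminus\bigcup_{i\in I\setminus I'}W_{a+\eps_i},$$
where $a$ is a fixed vector with $a_i=(R-R_0)d_i$ for $i\in I'$. These sets are
irreducible and closed in the cylinder, so each $R$-block $W'$ is one of them.
Then $Y(W',a')=Y(W,a+a')$ for all $a'\in\NN^{I'}$, and by the choice of $R$
redundancy of $a+a'$ does not depend on $a'$.
\end{proof}

\begin{prop}
\label{finite}
For every $K$ the set of strata which meet $\Omega_K^*$ is the disjoint union of
finitely many series.
\end{prop}

\begin{proof}
By lemma \ref{pieces} we can divide $j^k\Omega_K^*$ into finitely many pieces,
each with respect to its own coordinate system. A stratum $X$ which meets the
open cylinder $\Omega^*_K$ has a dense open subset over exactly one piece. So it
suffices to consider the strata which belong in this sense to a given piece.

Choose $R$ as in lemma \ref{threshold}. For such a stratum $X$ take a component
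of $\pi^{-1}(X)$ with dense image in $X$. Its generic orders are finite, and a
dense subset of it lies in some $W_a$ with the same generic orders. So
$X\subset Y(W,a)$ and $\mu(X)=\mu(Y(W,a))$, which implies $\overline X=Y(W,a)$.

By lemma \ref{threshold} all $Y(W,b)$ are then closures of strata, and these
belong to the same piece. By \eqref{linear} and the first part of lemma
\ref{order} they form a series of rank $|I|$, with the group induced by the
stabilizer of $W$. By the second part the series of two blocks consist of the
same strata or are disjoint.
\end{proof}

\section{conclusion}

We can now combine the uniform bound of the second section with the result just
obtained.

\begin{proof}[Proof of Main Theorem \ref{mainA}]
The first claim is part of corollary \ref{step}. By proposition \ref{uniform}
there is $K$ such that all strata of modality $m$ meet $\Omega_K^*$. Among the
series of proposition \ref{finite} we keep those of modality $m$.
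\end{proof}

\begin{proof}[Proof of Main Theorem \ref{mainB}]
Take the same $K$. Among the series of proposition \ref{finite} consider now those
of modality greater than $m$. Let $C$ be the union of $E\setminus\Omega_K^*$ with
the closures of their initial members $X_0$. It is a closed cylinder.

An isolated germ in $C$ has modality greater than $m$ by proposition
\ref{uniform} and lemma \ref{excess}. Conversely let $f\in\Omega_K^*$ be isolated
of modality greater than $m$. By (b) it lies in a stratum of modality greater
than $m$. This is a member $X_a\subset\overline{X_0}$ of one of our series, so
$f\in C$. Hence the isolated germs in $C$ are exactly those of modality greater
than $m$.

It remains to see that each irreducible component $Y$ of $C$ is the closure of a
stratum. Choose $f\in Y$ on no other component and with $\mu(f)=\mu(Y)$. It lies
in a stratum $X$ of modality greater than $m$. Then $X\subset C$, so $X\subset Y$,
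and $\overline X=Y$ by maximality.
\end{proof}

\begin{remark}
\label{stable}
The germs of corank at least $c$ form an irreducible closed cylinder of
codimension $c(c+1)/2$ with generic Milnor number $2^c$. By lemma \ref{excess} an
isolated germ of corank $c$ has modality at least $2^c-1-c(c+1)/2$. So up to
stable equivalence all singularities of modality at most $m$ occur in a number of
variables bounded in terms of $m$. With the splitting lemma it follows also that
$k(m)$ can be chosen independently of $n$.
\end{remark}

\begin{cor}
Let $s_m(\mu)$ be the number of strata of modality $m$ and Milnor number $\mu$.
Then $\sum_\mu s_m(\mu)t^\mu$ is a rational function with poles at roots of unity
only. So $s_m(\mu)$ is a quasi-polynomial for large $\mu$.
\end{cor}

\begin{proof}
We count the orbits in $\NN^r$ with Burnside's lemma. A series contributes
$$\frac{t^{\mu(X_0)}}{|G|}\sum_{\sigma\in G}\ \prod_{c}\frac1{1-t^{|c|}},$$
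where $c$ runs through the cycles of $\sigma$.
\end{proof}

\begin{examp}
For $m=1$ and $n\geq3$ Arnold's list consists of series of rank $3,2,1$, which
begin with $P_8,X_9,J_{10}$, and of fourteen series of rank zero. The function is
$$\frac{t^8}{(1-t)(1-t^2)(1-t^3)}+\frac{t^9}{(1-t)(1-t^2)}+\frac{t^{10}}{1-t}
+t^{10}(1+3t+6t^2+3t^3+t^4).$$
\end{examp}

\begin{cor}
Every infinite set of strata of bounded modality contains an infinite sequence of
distinct strata, each adjacent to the preceding one.
\end{cor}

\begin{proof}
Infinitely many of them belong to one series, and every infinite subset of
$\NN^r$ contains an infinite increasing sequence.
\end{proof}

Non-isolated singularities play no part in our definition. We finally show that
they can be recovered from it, and that the modality singles out the stems among
them.

\begin{thm}
For a non-isolated germ $f\in E$ the following are equivalent:
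\begin{enumerate}
\item $f$ is a stem,
\item for some $l$ all isolated germs with the same $l$-jet as $f$ have the same
modality,
\item $f$ is an $\mm$-adic limit of isolated germs of bounded modality.
\end{enumerate}
For every series of rank $r>0$ there is a stem in the closure of all its members.
For the series constructed in proposition \ref{finite} it can be chosen with
exactly $r$ critical branches.
\end{thm}

\begin{proof}
A stem lies in some $\Omega_K^*$ by proposition \ref{polar}. By proposition
\ref{finite} the isolated germs in $\Omega_K^*$ have modality at most some $M$. So
the second condition holds if $l$ is at least $K+1$ and all $k(m)$, $m\leq M$. The
second condition obviously implies the third, and the third implies the first by
proposition \ref{bad}.

Given a series of modality $m$ and positive rank, apply lemma \ref{compact} to
$U_m$ and the closures of the $X_{(j,\dots,j)}$. We get a germ in all
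$\overline{X_a}$. It has $\mu=\infty$ and $\kappa<\infty$, so it is a stem.

If the series comes from a block $W$, start with any point of $W$. Use the flows
of proposition \ref{flow} to annihilate the $c_{i,j}$ with $i\in I$, $j\geq Rd_i$,
in order of increasing weight. The process converges $\mm$-adically to a point of
all $W_a$. There $\nu_i=\infty$ precisely for $i\in I$, and lemma \ref{milnor}
gives the last claim.
\end{proof}

\section{questions and conjectures}

Our proof gives no value for $k(m)$, since the constant $K$ comes from lemma
\ref{compact}. It would be interesting to have an explicit bound, and to know how
the maximal rank of a series grows with the modality.

The families of growing modality mentioned in the introduction have limits whose
transversal type is worse than $A_1$. Their polar curves degenerate, and section
\ref{fam} does not apply. But the Milnor number of a generic hyperplane section
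is still bounded, and Arnold's tables suggest:

\begin{conj}
Consider the strata in $n$ variables whose general member has a generic hyperplane
section of Milnor number at most a given bound. Then the sum of
$t^{\mu(X)}z^{\md X}$ over these strata is a rational function of $t$ and $z$.
\end{conj}

Finally, we have used right equivalence in an essential way, for lemma \ref{add}
rests on the critical values. We do not know a substitute for it in the contact
classification, but we expect the result to persist.

\begin{conj}
For every $m$ a jet of bounded order decides whether an isolated hypersurface
singularity has contact modality at most $m$.
\end{conj}

\begin{thebibliography}{AGV}

\bibitem[A1]{A1}
V.\,I.~Arnold, {\it Critical points of smooth functions and their normal forms},
Russian Math.\ Surveys 30:5 (1975), 1--75.

\bibitem[A2]{A2}
V.\,I.~Arnold (ed.), {\it Arnold's Problems}, Springer and PHASIS, 2004.

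\bibitem[AGV]{AGV}
V.\,I.~Arnold, S.\,M.~Gusein-Zade, A.\,N.~Varchenko, {\it Singularities of
Differentiable Maps I}, Birkh\"auser, 1985.

\bibitem[DL]{DL}
J.~Denef, F.~Loeser, {\it Germs of arcs on singular algebraic varieties and
motivic integration}, Invent.\ Math.\ 135 (1999), 201--232.

\bibitem[FM]{FM}
T.~de Fernex, M.~Musta\c{t}\u{a}, {\it Limits of log canonical thresholds},
Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ 42 (2009), 491--515.

\bibitem[Ga]{Ga}
A.\,M.~Gabrielov, {\it Bifurcations, Dynkin diagrams, and modality of isolated
singularities}, Funct.\ Anal.\ Appl.\ 8 (1974), 94--98.

\bibitem[GN]{GN}
G.-M.~Greuel, H.\,D.~Nguyen, {\it Right simple singularities in positive
characteristic}, J.\ reine angew.\ Math.\ 712 (2016), 81--106.

\bibitem[Gr]{Gr}
A.~Grothendieck, {\it Cohomologie locale des faisceaux coh\'erents et
th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

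\bibitem[Io]{Io}
I.\,N.~Iomdin, {\it Complex surfaces with a one-dimensional set of
singularities}, Siberian Math.\ J.\ 15 (1974), 748--762.

\bibitem[La]{La}
F.~Lazzeri, {\it A theorem on the monodromy of isolated singularities},
Ast\'erisque 7--8 (1973), 269--275.

\bibitem[Pe]{Pe}
R.~Pellikaan, {\it On hypersurface singularities which are stems},
Compositio Math.\ 71 (1989), 229--240.

\bibitem[Sc]{Sc}
R.~Schrauwen, {\it Series of Singularities and Their Topology}, thesis,
Utrecht, 1991.

\bibitem[S1]{S1}
D.~Siersma, {\it Isolated line singularities}, Proc.\ Sympos.\ Pure Math.\ 40,
part 2 (1983), 485--496.

\bibitem[S2]{S2}
D.~Siersma, {\it The monodromy of a series of hypersurface singularities},
Comment.\ Math.\ Helv.\ 65 (1990), 181--197.

\bibitem[Sv]{Sv}
Y.~Svoray, {\it Determinacy and modality in positive characteristic},
arXiv:2610.07092.

\bibitem[Te]{Te}
B.~Teissier, {\it Cycles \'evanescents, sections planes et conditions de
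Whitney}, Ast\'erisque 7--8 (1973), 285--362.

\bibitem[To]{To}
J.-C.~Tougeron, {\it Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.

\end{thebibliography}

\end{document}
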